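\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\res}{res}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
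\newcommand{\cS}{\mathcal{S}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\tp}{\,{}^t\!}

\begin{document}

\title{Symmetric Matrix Models for Arbitrary Irreducible Representations of $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

Fix a finite extension $F$ of $\mathbb{Q}_p$, with $p$ odd, and write $G_n=\GL_n(F)$. This group acts by $g\cdot\nu=g\nu\tp g$ on the set $\cS_n$ of invertible symmetric matrices. The stabilizer of $\nu$ is an orthogonal group $\Or(\nu)$. For an irreducible smooth complex representation $\pi$ of $G_n$, put
$$m(\pi)=\dim\Hom_{G_n}(\pi,C^\infty(\cS_n))=\sum_{\nu\in G_n\backslash\cS_n}\dim\Hom_{\Or(\nu)}(\pi,1).$$
This is the dimension of Hakim's space of {\it symmetric matrix models} of $\pi$.

Call a supercuspidal representation $\rho$ {\it even} or {\it odd} according to the value of its central character at $-1$. Hakim \cite{H} proved that a tame $\rho$ has $m(\rho)=4$ if it is even and $m(\rho)=0$ if it is odd. Zou \cite{Zo} removed the tameness hypothesis. In this paper we determine $m(\pi)$ for {\it every} irreducible representation $\pi$.

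Write $\rho(s)=\rho\otimes|\det|^s$. We say that $\pi$ {\it lies on the line of $\rho$} if its supercuspidal support consists of representations $\rho(i)$ with $i\in\Z$. Every irreducible representation is parabolically induced from irreducible representations on distinct lines \cite{Ze}. If $\pi$ lies on the line of $\rho$ and its support has $k$ terms, the theory of types attaches to it a finite-dimensional simple module $\bM(\pi)$ over an affine Hecke algebra $\cH_k$. This algebra has a parameter $Q=v^2$, a power of $p$ depending on $\rho$; we take $v>1$. It is generated by $T_1,\dots,T_{k-1}$, which satisfy the braid relations, and commuting invertible elements $X_1,\dots,X_k$, with
$$(T_i-v)(T_i+v^{-1})=0,\qquad T_iX_iT_i=X_{i+1},\qquad T_iX_j=X_jT_i\quad(j\ne i,i+1).$$

Put $\xi=v-v^{-1}$. Let $W=\C e_0\oplus\C e_1$, and define $\tau\in\End(W\otimes W)$ by
$$\tau(e_a\otimes e_a)=-v^{-1}e_a\otimes e_a,\quad \tau(e_1\otimes e_0)=e_0\otimes e_1,\quad \tau(e_0\otimes e_1)=e_1\otimes e_0+\xi\, e_0\otimes e_1.$$
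It is diagonalizable, with eigenvalues $v$ and $-v^{-1}$. Here and later, a subscript $i$ on an operator such as $\tau$ means that it acts in tensor positions $i$ and $i+1$.

\begin{theorem}\label{main}
If $\pi_1,\dots,\pi_s$ are irreducible and lie on distinct lines, then $m(\pi_1\times\dots\times\pi_s)=\prod m(\pi_i)$. Now let $\pi$ be irreducible, on the line of $\rho$, with $k$ terms in its support.
\begin{enumerate}
\item[{\rm(1)}] Suppose $\rho$ is even. Then $m(\pi)$ is the dimension of the space of bilinear maps $\phi:W^{\otimes k}\times W^{\otimes k}\to\bM(\pi)$ with the following property. For every $i$ and all eigenvectors $w,w'$ of $\tau_i$, the vector $\phi(w,w')$ is annihilated by
$$\begin{cases}
T_i+v^{-1}&\text{if both eigenvalues are }-v^{-1},\\
T_i-v&\text{if the eigenvalues differ},\\
(QX_{i+1}-X_i)(vT_i+1)-(Q^2-1)(X_i+X_{i+1})&\text{if both eigenvalues are }v.
\end{cases}$$
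\item[{\rm(2)}] Suppose $\rho$ is odd. If $k$ is odd then $m(\pi)=0$. If $k$ is even then $m(\pi)$ is the dimension of the subspace of $\bM(\pi)$ annihilated by
\begin{equation}\label{oddrel}
T_i+v^{-1},\quad X_i-QX_{i+1}\quad(i\text{ odd}),\qquad (T_{i-1}-T_{i+1})T_i\quad(i\text{ even}),
\end{equation}
where $1\le i<k$.
\end{enumerate}
\end{theorem}

When $k=1$ there are no equations in (1), and the dimension is $2\cdot2=4$. In general, the equations depend on $F$ and $\rho$ only through $Q$ and the parity of $\rho$.

\subsection{Explicit dimensions}

On an odd line, the problem is equivalent to that of symplectic periods. Let $\hat\pi$ be the Zelevinsky dual of $\pi$.

\begin{theorem}\label{symplectic}
If $\pi$ is an irreducible representation of $G_n$ on an odd line, then
$$m(\pi)=\dim\Hom_{\Sp_n(F)}(\hat\pi,1),$$
where the right side is read as $0$ for odd $n$. In particular, $m(\pi)\le1$.
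\end{theorem}

Classifications of representations with a symplectic period, such as the one for ladders in \cite{MOS}, therefore apply directly.

For integers $\alpha\le\beta$, let $\delta[\alpha,\beta]$ be the essentially square-integrable representation with support $\rho(\alpha),\dots,\rho(\beta)$. Its {\it length} is $\beta-\alpha+1$. If $\alpha_1<\dots<\alpha_t$, the product $\delta[\alpha_1,\beta_1]\times\dots\times\delta[\alpha_t,\beta_t]$ has a unique irreducible subrepresentation $L([\alpha_j,\beta_j]_j)$. It is a {\it ladder representation} if also $\beta_1<\dots<\beta_t$.

\begin{theorem}\label{closed}
\begin{enumerate}
\item[{\rm(1)}] Let $\pi=\delta_1\times\dots\times\delta_t$ be irreducible and generic, with each $\delta_i$ essentially square-integrable. Then $m(\pi)=\prod m(\delta_i)$. If $\delta$ has length $a$, then $m(\delta)=(a+1)^2$ on an even line. On an odd line, $m(\delta)$ is $1$ for even $a$ and $0$ for odd $a$.
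\item[{\rm(2)}] Let $\pi=L([\alpha_j,\beta_j]_{1\le j\le t})$ be a ladder representation on an even line. Put $a_j=\beta_j-\alpha_j+1$, $n_j=\beta_j-\alpha_{j+1}+2$, and
$$\Gamma=\prod_{j=1}^t\{0,\dots,a_j\},\qquad \Gamma_j=\{\bc\in\Gamma: c_j\ge n_j,\ c_{j+1}\le a_{j+1}-n_j\}.$$
Then $m(\pi)$ is the number of pairs $(\bc,\bc')\in\Gamma\times\Gamma$ such that, for each $j<t$, at least one of $\bc,\bc'$ lies in $\Gamma_j$.
\item[{\rm(3)}] For the Speh representation $\pi=L([j,j+a-1]_{1\le j\le t})$ on an even line,
$$m(\pi)=\begin{cases}(a+1)^2&\text{if }t=1,\\ 2(a+1)^2-1&\text{if }t=2,\\ 2(a+1)^2&\text{if }t\ge3.\end{cases}$$
\end{enumerate}
\end{theorem}

For the trivial representation, (3) gives $4,7,8,8,\dots$, which are the numbers of classes of quadratic forms in $1,2,3,4,\dots$ variables.

These results suggest extending Hakim's criterion as follows: an irreducible representation whose supercuspidal support is entirely even should have a symmetric matrix model. That statement is false.

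\begin{theorem}\label{counter}
Let $(b_1,\dots,b_{13})=(13,14,15,20,21,22,16,17,18,19,23,24,25)$. On any even line, $\pi=L([j,b_j]_{1\le j\le13})$ has $m(\pi)=0$. In particular, $\GL_{169}(F)$ has an irreducible representation with Iwahori-fixed vectors that no orthogonal group distinguishes.
\end{theorem}

We have not tried to minimize the rank in this example. We do not treat $p=2$, and we do not separate the contributions of the individual orthogonal groups. For a general $\pi$, Theorem \ref{main} gives an explicit finite linear system rather than a closed formula. For instance, we do not know whether $m$ is multiplicative over the Speh factors of every unitary representation.

\subsection{Earlier work}

The supercuspidal case was developed in \cite{HM}, \cite{HL}, \cite{H} and \cite{Zo}, and we use Zou's results as input. Beyond that case, the closest work is by Wang and Zou \cite{WZ}, who obtained $(n+1)^2$ for the Steinberg representation from the geometry of the building. Theorem \ref{closed} recovers this value. (See \S\ref{sec:generic} for one point at which our results differ from theirs.) Shtotland \cite{Sh} describes the Iwahori-fixed functions on a general symmetric space in terms of Iwahori orbits. Studying a branching problem by identifying a Hecke module is also the approach of Chan and Savin \cite{CS}. Theorem \ref{symplectic} has a counterpart in the finite field multiplicity formulas of \cite{BKS}.

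Following Jacquet \cite{Ja}, Wang and Zou conjecture that for tempered $\pi$ the number $m(\pi)$ is a sum of squares of metaplectic Whittaker dimensions. Brubaker, Buciumas and Bump \cite{BBB} showed that metaplectic Whittaker functionals are governed by $R$-matrices. These two ideas suggest the two copies of $W^{\otimes k}$ in Theorem \ref{main}, although no covering group occurs in our proofs. Determining an $R$-matrix from the braid, unitarity and crossing relations is a method of \cite{ZZ}, and the constant relations that we meet on the way are those of \cite{BW}.

\subsection{Proof outline}

Let $M_k$ be the $\cH_k$-module attached to the compactly supported functions on symmetric matrices. We find generators and relations for it. In \S\ref{sec:hecke} we construct products $M_j\otimes M_l\to M_{j+l}$ and compute the cokernel when $j=1$. This suffices for odd lines (\S\ref{sec:odd}).

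On an even line, $M_1$ has rank four and $M_2$ is described by a $16\times16$ matrix $R(z)$ of rational functions. We do not compute this matrix. Instead we establish three properties of it in \S\ref{sec:even}, and show in \S\ref{sec:unique} that they determine its action on tensor powers up to isomorphism. In \S\ref{sec:formula} we build a matrix with the same properties from two copies of $W$ and deduce Theorem \ref{main}. Theorems \ref{closed} and \ref{counter} are proved in \S\ref{sec:eval}.

\section{Hecke modules of symmetric matrices}\label{sec:hecke}

Parabolic induction and Jacquet functors are normalized, and parabolic subgroups are upper triangular. Put $\cC_n=C_c^\infty(\cS_n)$ and $\cC_0=\C$. The automorphism $g\mapsto\tp g^{-1}$ preserves the isomorphism class of $\cC_n$. By the Gelfand--Kazhdan theorem, it carries each irreducible representation to its contragredient. Hence
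$$m(\pi)=\dim\Hom_{G_n}(\cC_n,\pi^\vee)=\dim\Hom_{G_n}(\cC_n,\pi).$$
We abbreviate the last space to $\Hom(\cC,\pi)$. It is finite-dimensional for every $\pi$ of finite length \cite{De}.

\subsection{Facts about types}

Let $\rho$ be an irreducible supercuspidal representation of $G_r$. By \cite{BK1}, it is compactly induced from an extended maximal simple type $(\bJ,\Lambda)$. Here $\bJ=\varpi^\Z J$, where $J$ is the maximal compact subgroup of $\bJ$ and $\varpi$ is a prime element of the field attached to the type. The additive span $\fJ$ of $J$ is an order with unit group $J$. Its quotient by its radical is a matrix algebra over a finite field. The $J$-stable lattices in $F^r$ form a single chain, whose hereditary order $\fA$ has radical $\varpi\fA$. Put $\lambda=\Lambda|J$ and $Q=|\det\varpi|^{-1}$.

For a smooth representation $\pi$ of $G_{kr}$, with Jacquet module $\pi'$ of type $(r,\dots,r)$, let
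$$\bM(\pi)=\Hom_{J^k}(\lambda^{\otimes k},\pi').$$
Let $X_i$ act by $\phi\mapsto\pi'(\varpi_i)^{-1}\circ\phi\circ\Lambda^{\otimes k}(\varpi_i)$, where $\varpi_i$ is $\varpi$ in the $i$-th block. Write $\cA_k=\C[X_1^{\pm1},\dots,X_k^{\pm1}]$ and $\cH_{j,l}=\cH_j\otimes\cH_l\subset\cH_{j+l}$, and similarly for more factors. We use the following facts.

\begin{itemize}
\item[{\bf H1.}] (\cite[\S\S5.6, 7.5, 7.6]{BK1}, \cite[\S\S7, 8]{BK2}.) The action of $\cA_k$ extends naturally to $\cH_k$. The functor $\bM$ is an equivalence from the Bernstein block of $\rho^{\otimes k}$ to the category of $\cH_k$-modules, and it kills the other blocks. The same holds for products of the groups $G_{jr}$. Jacquet functors correspond to restriction, and parabolic induction to coinduction. The module $\bM(\delta[\alpha,\beta])$ is the character $T_i\mapsto-v^{-1}$, $X_i\mapsto Q^{\beta+1-i}$.

\item[{\bf H2.}] (\cite[\S\S5.6, 7.2]{BK1}; see \cite{Bl} for the block form.) For $k=2$ there is a cover $(J_2,\lambda_2)$ of $(J\times J,\lambda\otimes\lambda)$ with
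$$J_2=\begin{pmatrix}J&\mathfrak L\\ \varpi\fJ&J\end{pmatrix}\subset\cI=\begin{pmatrix}\fA^\times&\fA\\ \varpi\fA&\fA^\times\end{pmatrix},\qquad\mathfrak L\supset\fJ.$$
Thus $\lambda_2$ is trivial on the two unipotent parts of $J_2$, and projection to the Jacquet module identifies $\Hom_{J_2}(\lambda_2,\pi)$ with $\bM(\pi)$. The element $T_1$ acts by an integral of operators $\pi(g)$ with $g\in\cI$. The element $X_1T_1$ acts by such an integral with $g\in\cI\Pi$, where $\Pi=\left(\begin{smallmatrix}0&\varpi^{-1}\\1&0\end{smallmatrix}\right)$ normalizes $\cI$.

\item[{\bf H3.}] Let $\sigma$ be a smooth representation of $G_{jr}\times G_{lr}$. The sections of $\Ind\sigma$ supported on the open orbit of the parabolic of type $(lr,jr)$ give an $\cH_{l,j}$-submodule $B\subset\bM(\Ind\sigma)$. It is $\bM(\sigma)$ with the two factors interchanged, and $\cH_{j+l}\otimes_{\cH_{l,j}}B\to\bM(\Ind\sigma)$ is bijective.
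\end{itemize}
Fact H3 is Bernstein's second adjointness theorem \cite{BeK}, translated by H1: both sides give the left adjoint of restriction, with the same unit.

\subsection{The filtration of a Jacquet module}

Let $\cD_j$ be $C_c^\infty(G_j)$ with the action of $G_j\times G_j$ given by
$$((g,g')\varphi)(x)=|\det g|^{1/2}\,|\det g'|^{-1/2}\,\varphi(g^{-1}x\tp g'^{-1}).$$
Its irreducible quotients are the representations $\pi(\frac12)\otimes\pi(-\frac12)$.

Let $P=MN$ be the parabolic subgroup of type $(a,b)$ in $G_n$. Stratify $\cS_n$ by the corank $j$ of the lower right $b\times b$ block. The next lemma is a case of the geometric lemma of \cite{BZ}.

\begin{lemma}\label{geometric}
The Jacquet module of $\cC_n$ along $P$ is filtered by the strata, with $j=0$ giving a subrepresentation. The $j$-th graded piece is parabolically induced from the representation $\cD_j\otimes\cC_{a-j}\otimes\cC_{b-j}$ of $G_j\times G_{a-j}\times G_{b-j}\times G_j$.
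\end{lemma}

\begin{proof}
The $P$-orbits in the stratum correspond to the orbits of this Levi subgroup on the matrices
$$\varepsilon=\begin{pmatrix}0&0&0&x\\0&\nu_1&0&0\\0&0&\nu_2&0\\ \tp x&0&0&0\end{pmatrix}.$$
Integration over $N$-orbits identifies the $N$-coinvariants of $C_c^\infty(P\cdot\varepsilon)$ with a representation compactly induced from the image in $M$ of the stabilizer $P_\varepsilon$. The inducing character is the modulus of $N/N_\varepsilon$.

The group $P_\varepsilon$ consists of the block upper triangular elements of $\Or(\varepsilon)$ with zero $(2,3)$ block. Its image is therefore $(G_j\times\Or(\nu_1)\times\Or(\nu_2))N'$, where $N'$ is the unipotent radical of the inducing parabolic of $M$. The group $N_\varepsilon$ is isomorphic to the space of alternating $j\times j$ matrices. The moduli of $g\in G_j$ on $N$, $N_\varepsilon$ and $N'$ are the powers of $|\det g|$ with exponents $n$, $j-1$ and $n-2j$. After normalization, the exponent is $n-(j-1)-\frac n2-\frac{n-2j}2=1$, as in $\cD_j$.
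\end{proof}

The identification of the open piece with $\cC_a\otimes\cC_b$ is given by the constant term
$$\ct(f)(\nu_1,\nu_2)=|\det\nu_1|^{-b/4}\,|\det\nu_2|^{a/4}\int_Nf(n\cdot(\nu_1\oplus\nu_2))\,dn.$$
Since $N$-orbits are closed, this formula defines an $M$-map from the whole Jacquet module to $C^\infty(\cS_a\times\cS_b)$.

\begin{lemma}\label{product}
Let $\pi_1,\pi_2$ have finite length. Frobenius reciprocity and restriction to the open piece give an isomorphism
$$\Hom(\cC,\pi_1\times\pi_2)\cong\Hom(\cC,\pi_1)\otimes\Hom(\cC,\pi_2)$$
in each of the following cases:
\begin{itemize}
\item no $\rho'$ in the support of $\pi_1$ has $\rho'(-1)$ in the support of $\pi_2$;
\item $\pi_1=\delta[\alpha,\beta]$, and $\rho(\alpha-1)$ is not in the support of $\pi_2$.
\end{itemize}
\end{lemma}

\begin{proof}
It suffices to show that all Ext groups from a piece with $j>0$ to $\pi_1\otimes\pi_2$ vanish. Apply second adjointness, and compare the actions on $\cD_j$ of the Bernstein centers of the two copies of $G_j$. A nonzero Ext group requires an irreducible subquotient $\sigma_1\otimes\dots\otimes\sigma_4$ of the opposite Jacquet module of $\pi_1\otimes\pi_2$ such that $\sigma_1(-1)$ and $\sigma_4$ have the same support. This is excluded in the first case. In the second case $\sigma_1$ has the form $\delta[\alpha,\alpha']$, so it is again excluded.
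\end{proof}

This proves the first assertion of Theorem \ref{main}.

\subsection{The modules $M_k$}

Put $M_k=\bM(\cC_{kr})$ and $\bV=M_1$. For $\pi$ on the line of $\rho$ we have
$$\Hom(\cC,\pi)=\Hom_{\cH_k}(M_k,\bM(\pi)).$$
The open pieces give injective $\cH_{j,l}$-maps $M_j\otimes M_l\to M_{j+l}$. They are associative by Fubini's theorem, and we write them as products. Thus $\bV^k\subset M_k$ is a copy of $\bV^{\otimes k}$.

The module $\bV$ is graded by the value of $|\det\nu|$ on the support, and $X_1$ shifts the grading. Hence $\bV$ is a free $\cA_1$-module. Its rank is $\dim\bV/(X_1-1)\bV=m(\rho)$.

\begin{lemma}\label{cokernel}
\begin{enumerate}
\item[{\rm(1)}] The $\cA_2$-module $D=M_2/\bV^2$ is isomorphic to $\cA_2/(X_1-QX_2)$.
\item[{\rm(2)}] For $k\ge2$, multiplication induces isomorphisms
\begin{align*}
\cH_{1,k-1}\otimes_{\cH_{1,1,k-2}}(D\otimes M_{k-2})&\cong M_k/\bV M_{k-1},\\
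\cH_{k-1,1}\otimes_{\cH_{k-2,1,1}}(M_{k-2}\otimes D)&\cong M_k/M_{k-1}\bV.
\end{align*}
\item[{\rm(3)}] There is a unit $\gamma\in\cA_3$ such that $T_2(dw)-\gamma T_1(wd)\in M_2\bV+\bV M_2$ for all $d\in M_2$ and $w\in\bV$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{geometric} with $a=r$ or $b=r$. Since $\rho$ is supercuspidal, $\bM$ kills the pieces with $0<j<r$. In particular $D=\bM(\cD_r)$. Composing $\lambda$ with $g\mapsto\tp g^{-1}$ gives a type conjugate to $\lambda^\vee$. So $D$ is free of rank one over the Hecke algebra $\C[X_1^{\pm1}]$ of $\lambda$. The relation $X_1=QX_2$ is read off from the quotients of $\cD_r$. This proves (1).

In the induced representation attached to $j=r$, the open orbit of H3 is the locus where the lower right block of size $(k-2)r$ is invertible (if $a=r$), or where that of size $2r$ is invertible (if $b=r$). So the submodule $B$ of H3 is the image of $M_2M_{k-2}$, respectively $M_{k-2}M_2$. This proves (2).

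For (3), first take any representation $\sigma$ of $G_r\times G_r$. By H3, $\bM(\Ind\sigma)=B\oplus T_1B$, and $B$ is the kernel of evaluation at $1$. Hence the composite
$$\bM(\sigma)\cong B\xrightarrow{\ T_1\ }\bM(\Ind\sigma)\longrightarrow\bM(\sigma)$$
is bijective. It is natural in $\sigma$, so it is multiplication by a fixed unit of $\cA_2$. Now $M_3/(M_2\bV+\bV M_2)$ is the contribution of the closed set of block anti-triangular matrices. Integration over unipotent orbits identifies it with $D\otimes\bV$. Each of the two induced representations in (2) maps to it by evaluation at $1$. Thus the images of $T_2(dw)$ and $T_1(wd)$ are fixed unit multiples of the class of $d\otimes w$.
\end{proof}

\section{Odd lines}\label{sec:odd}

\subsection{Proof of Theorem \ref{main} (2)}

Suppose $\rho$ is odd. Then $\bV=0$, because $-1$ acts trivially on $\cS_r$. By Lemma \ref{cokernel}, $M_k=0$ for odd $k$, and $M_2=D$. The center of $\cH_2$ maps onto $\cA_2/(X_1-QX_2)$, so $T_1$ commutes with $X_1$ on $D$. Hence $T_1^2=Q^{-1}$ on $D$, and the quadratic relation gives $T_1=-v^{-1}$. It remains to prove the following.

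\begin{proposition}\label{oddpres}
For even $k$, the module $M_k$ is the quotient of $\cH_k$ by the left ideal generated by \eqref{oddrel}.
\end{proposition}

\begin{proof}
First let $k=4$. The submodule $D^2$ is free of rank one over $\C[a^{\pm1},b^{\pm1}]$, where $a=X_2$ and $b=X_4$. Let $\bm$ be a generator. Lemma \ref{cokernel} (2) gives
$$M_4=D^2\oplus T_2D^2\oplus T_3T_2D^2=D^2\oplus T_2D^2\oplus T_1T_2D^2.$$
Therefore
\begin{equation}\label{rankfour}
T_1T_2\bm=T_3T_2\gamma\bm+T_2\gamma'\bm+\gamma''\bm
\end{equation}
with $\gamma,\gamma',\gamma''\in\C[a^{\pm1},b^{\pm1}]$. Here $\gamma$ is a unit, since both $T_1T_2\bm$ and $T_3T_2\bm$ generate the $\cA_4$-module $M_4/(D^2+T_2D^2)$.

On $T_2D^2$, modulo $D^2$, the elements $X_1,\dots,X_4$ act as $Qa,Qb,a,b$. We also have $X_2T_1=T_1X_1+\xi X_2$ and $X_3T_3=T_3X_4-\xi X_4$. Applying $X_2-QX_3$ to \eqref{rankfour} and working modulo $D^2$, we obtain
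$$\xi b(1-\gamma)=(b-a)\gamma'.$$
So $\gamma=1$ when $a=b$, which forces $\gamma=(a/b)^e$ for some $e\in\Z$. Multiplying $\bm$ by a monomial $f(a,b)$ multiplies $\gamma$ by $f(b,a)/f(a,b)$. We may thus arrange that $\gamma=1$, and then $\gamma'=0$. By the braid relations, $T_1T_2\bm$ and $T_3T_2\bm$ lie in the $(-v^{-1})$-eigenspace of $T_2$. Hence so does $\gamma''\bm$, and $\gamma''=0$ because $D^2\cap T_2D^2=0$.

Now let $k=2l$. If $\bd$ generates $D$ and $e$ is the exponent attached to the generator $\bd^2$, it follows that
$$\bm=\prod_{j=1}^lX_{2j}^{-ej}\cdot\bd^l\in M_k$$
is annihilated by \eqref{oddrel}. We obtain a map $M'_k\to M_k$ from the module presented by \eqref{oddrel}, whose generator we also call $\bm$.

We have
\begin{equation}\label{cosets}
\cH_k=\sum_{j=0}^{k-1}\cH_{1,k-1}T_1\cdots T_j.
\end{equation}
In $M'_k$, the vector $T_1\cdots T_j\bm$ equals $-v^{-1}T_1\cdots T_{j-1}\bm$ for odd $j$, and $T_{j+1}T_jT_1\cdots T_{j-2}\bm$ for even $j>0$. Hence $M'_k=\cH_{1,k-1}\bm$, and so $M'_k$ is a quotient of $\cH_{1,k-1}\otimes_{\cH_{1,1,k-2}}(D\otimes M'_{k-2})$. By induction and Lemma \ref{cokernel} (2), this induced module maps isomorphically to $M_k$. (The factor $\prod_{j\ge2}X_{2j}^{-e}$ that arises here is harmless: we run the induction for all the vectors $(\prod_jX_{2j})^i\bm$, $i\in\Z$, which satisfy the same relations.) Thus $M'_k\cong M_k$.
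\end{proof}

\subsection{Proof of Theorem \ref{symplectic}}

Replace $\cS_n$ by the set of invertible alternating matrices. In Lemma \ref{geometric}, the group $N_\varepsilon$ becomes the space of symmetric $j\times j$ matrices, so the exponent $1$ becomes $-1$. Heumos and Rallis \cite{HR} prove that an irreducible representation has at most one symplectic period up to scalars, and that a generic one has none. Thus $M_1=0$ again. The preceding argument now applies with $v$ replaced by $-v^{-1}$ and $Q$ by $Q^{-1}$, a change that does not affect the relations of $\cH_k$.

The two resulting left ideals are exchanged by the automorphism
$$T_i\mapsto\xi-T_{k-i},\qquad X_i\mapsto X_{k+1-i}$$
of $\cH_k$. Twisting by it respects parabolic induction, with the order of the factors reversed. It also carries $\delta[\alpha,\beta]$ to Zelevinsky's representation attached to the same segment. It therefore induces the Zelevinsky involution on the Grothendieck ring of the line, and the theorem follows.\hfill$\square$

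\section{The $R$-matrix of an even line}\label{sec:even}

In this section $\rho$ is even. We regard elements of $\bV$ as compactly supported $J$-equivariant functions from $\cS_r$ to the space of $\lambda^\vee$.

\subsection{Rank one}

Put $\theta_\nu(g)=\nu\tp g^{-1}\nu^{-1}$, and note that $\bJ\cap\Or(\nu)=J\cap\Or(\nu)$. We use two results of Zou \cite[Theorem 1.4 and \S\S5--6]{Zo}:
\begin{itemize}
\item $m(\rho)=4$.
\item If $\Hom_{\bJ\cap\Or(\nu)}(\Lambda,1)$ is nonzero, then it has dimension one, $\theta_\nu(\bJ)=\bJ$, and $\Lambda\circ\theta_\nu\cong\Lambda^\vee$.
\end{itemize}
Fix $\nu_0$ for which this space is nonzero. Then $x\mapsto\nu_0\tp x\nu_0^{-1}$ preserves $J$, $\fJ$, $\fA$ and $\varpi J$. For $a\in\Z$, put $\Omega_a=\cS_r\cap\varpi^{-a}J\nu_0$, and let $U_a\subset\bV$ consist of the functions supported on $\Omega_a$.

\begin{lemma}\label{rankone}
Every $J$-equivariant function from $\cS_r$ to $\lambda^\vee$ is supported on $\bigcup_a\Omega_a$. We have $\bV=\bigoplus_aU_a$, $X_1U_a=U_{a+2}$, and $\dim U_a=2$.
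\end{lemma}

\begin{proof}
If $\nu$ is in the support of such a function, then $\nu\nu_0^{-1}$ normalizes $(\bJ,\Lambda)$ and hence lies in $\bJ$. This gives everything except the dimension. Since $\dim U_0+\dim U_1=4$, it is enough to show that $\Omega_a$ has at most two $J$-orbits.

Suppose that $\nu$ and $u\nu$ are both symmetric, where $u$ lies in a pro-$p$ group. The square root of $u$ in that group is a limit of powers of $u$, so
\begin{equation}\label{sqrt}
u\nu=u^{1/2}\cdot\nu.
\end{equation}
Fix $\nu\in\Omega_a$ and put $x^*=\nu\tp x\nu^{-1}$. Then $\Omega_a=\{x\nu:x=x^*\in J\}$. By \eqref{sqrt}, the orbit of $x\nu$ is determined by the orbit of the image of $x$ modulo the radical of $\fJ$. These images correspond to nondegenerate forms of one kind (symmetric, alternating or hermitian) on a fixed space over a finite field. There are at most two classes of such forms.
\end{proof}

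Say that a function on $\cS_{kr}$ has {\it degree} $d$ if it is supported where $|\det|=Q^d|\det\nu_0|^k$. This grades $M_k$, and degrees add under products. The space $U_a$ has degree $a$, each $T_i$ has degree $0$, and each $X_i$ has degree $2$. The module $D$ has a generator supported on $x\in J\nu_0$, which has degree $0$.

\subsection{An exchange relation}

\begin{lemma}\label{exchange}
In $M_2$ we have $T_1(U_1U_0)=U_0U_1$.
\end{lemma}

\begin{proof}
Let $\phi\in U_1\otimes U_0$. Define a function $f$ on $\cS_{2r}$ by $f(n\cdot(\nu_1\oplus\nu_2))=\phi(\nu_1,\nu_2)$ for $n\in J_2\cap N$, and by $f=0$ elsewhere. It is equivariant under $J_2\cap P$. We claim that it is equivariant under $J_2$.

Let $\nu=\nu_1\oplus\nu_2$ with $\nu_1\in\Omega_1$ and $\nu_2\in\Omega_0$. Write $n(x)$ and $\bar n(x)$ for the upper and lower unipotent matrices with off-diagonal block $x$. For $x\in\varpi\fJ$, the matrix $x'=\nu_1\tp x\nu_2^{-1}$ lies in $\fJ$. Put
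$$u=(1+x'x)^{-1}\oplus(1+xx'),\qquad n=n(x'(1+xx')^{-1}).$$
Direct multiplication gives
$$\bar n(x)\,n(x')=n\,u\,\bar n((1+xx')^{-1}x),\qquad \bar n(x)\cdot\nu=n\cdot(u\nu).$$
The first identity shows that $u\in\ker\lambda_2$. Since $u$ lies in the pro-$p$ group $(1+\varpi\fJ)\times(1+\varpi\fJ)$, also $u^{1/2}\in\ker\lambda_2$. The second identity and \eqref{sqrt} give $\bar n(x)\cdot\nu=nu^{1/2}\cdot\nu$, with $nu^{1/2}\in P\cap\ker\lambda_2$. The Iwahori decomposition of $J_2$ now proves the claim.

The image of $f$ in $M_2$ is a positive multiple of $\phi$. By H2, $X_1T_1f$ is supported on the $\cI$-orbits of the matrices $\Pi\cdot\nu=\nu_1'\oplus\nu_2'$, where $\nu'_1\in\Omega_2$ and $\nu'_2\in\Omega_1$. The lower right block of a point of such an orbit is $x\nu'_1\tp x+g\nu'_2\tp g$, with $x\in\varpi\fA$ and $g\in\fA^\times$. The first term lies in $\fA\nu_0$ and the second in $\varpi^{-1}\fA^\times\nu_0$. So the block is invertible and of degree $1$. The total degree is $3$, and therefore $X_1T_1\phi\in U_2U_1=X_1(U_0U_1)$. Equality follows by comparing dimensions.
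\end{proof}

\subsection{A residue}

Adjoin square roots $y_i$ of the $X_i$, each of degree $1$. Put $V_0=U_0$, $V_1=y_1^{-1}U_1$ and $V=V_0\oplus V_1$. Then $\bV^k$ is a lattice in $\C(y_1,\dots,y_k)\otimes V^{\otimes k}$. When $k=2$, write $z=y_1/y_2$.

Let $\bd\in M_2$ have degree $0$ and map to a generator of $D$. Then
$$\tilde c(z)=(z^2-Q)\,\bd$$
lies in $\bV^2$ and has degree $0$. It is a Laurent polynomial in $z$, with even part in $V_0\otimes V_0$ and odd part in $V_1\otimes V_1$. Write $c=\tilde c(v)=c_0+c_1$, with $c_a\in V_a\otimes V_a$.

\begin{lemma}\label{residue}
The tensor $c$ is nonzero, and it is either symmetric or antisymmetric. The $\cA_2$-module $M_2$ is torsion-free.
\end{lemma}

\begin{proof}
The function $\ct(\bd)$ is a formal sum of terms in the spaces $U_j\otimes U_{-j}=z^jV_a\otimes V_a$, where $a\equiv j \pmod 2$. The terms vanish for $j\ll0$, since the lower right block is bounded on a compact set. Thus $\ct(\bd)$ is the expansion of $\tilde c(z)/(z^2-Q)$ at $z=0$. For $j\gg0$ its $j$-th term is $-v^{-j-2}z^jc_a$.

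We compute these terms in another way. Let $f\in\cC_{2r}$ and $t\in F^\times$, and let $\nu_1,\nu_2$ range over a compact set. In what follows we ignore positive factors that depend only on $|t|$ and the $|\det\nu_i|$. Then
$$\ct(f)(t^{-2}\nu_1,t^2\nu_2)=\int f\begin{pmatrix}t^{-2}(\nu_1+x\nu_2^{-1}\tp x)&x\\ \tp x&t^2\nu_2\end{pmatrix}dx.$$
For small $t$ we may replace $t^2\nu_2$ by $0$. This confines $x$ to a compact subset of $G_r$, where $x\mapsto x\nu_2^{-1}\tp x$ is a submersion. So for small $t$ the integral is
$$\cK_\varphi(\nu_1,\nu_2)=\int_{x\nu_2^{-1}\tp x=-\nu_1}\varphi(x),\qquad\text{where}\quad\varphi(x)=\int f\begin{pmatrix}s&x\\ \tp x&0\end{pmatrix}ds.$$
The first integral uses the fiber measure, and the second is over all symmetric $s$. Up to a power of $|\det x|$, the function $\varphi$ is the image of $f$ in $\cD_r$. A central element $t$ acts on $\bV$ as a scalar times a power of $X_1$. It follows that $c_a$, viewed as a function on $\Omega_a\times\Omega_a$, is a nonzero multiple of $\cK_\varphi$, where $\varphi$ spans the part of $D$ of degree $2a$.

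The function $\cK_\varphi(-\nu_1,\nu_2^{-1})$ is the integral kernel of the action of $\varphi\in C_c^\infty(G_r)$ on $\cC_r$. The translates of the coordinates of elements of $D$ span the two-sided ideal of $C_c^\infty(G_r)$ attached to the block of $\rho$. This ideal acts nontrivially on $\cC_r$, since $\bV\ne0$. If $c$ were zero, every element of $M_2$ would have a compactly supported constant term, and all these kernels would vanish. Hence $c\ne0$.

When $|\det\nu_1|=|\det\nu_2|$, transposition of $x$ exchanges the fibers over $(\nu_1,\nu_2)$ and $(\nu_2,\nu_1)$. It preserves their measures, since $\nu\mapsto-x\nu^{-1}\tp x$ preserves the invariant measure on $\cS_r$. Transposing $x$ and exchanging the two factors of $\lambda^\vee\otimes\lambda^\vee$ acts by a sign on each graded line of $D$. This operation exchanges $X_1$ and $X_2$ up to positive scalars, and $X_1=QX_2$ on $D$. So the sign is the same on all the lines, and $c_0$ and $c_1$ have the same symmetry.

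Finally, $M_2$ is obtained from the free module $\bV^2$ by adjoining $\bd$ with the single relation $(z^2-Q)\bd=\tilde c$. The prime element $z^2-Q$ of $\cA_2$ does not divide $\tilde c$, so there is no torsion.
\end{proof}

\subsection{Orthogonal $R$-matrices}

Put $h(z)=\xi z/(z^2-1)$, so that $h(1/z)=-h(z)$.

\begin{definition}
An {\bf orthogonal $R$-matrix} consists of a space $V=V_0\oplus V_1$, with $\dim V_0=\dim V_1=2$, and a rational function $R(z)$ with values in $\End(V\otimes V)$, such that:
\begin{itemize}
\item[{\bf R1.}] $R_1(z)R_2(zz')R_1(z')=R_2(z')R_1(zz')R_2(z)$ and $R(z)R(1/z)=1-h(z)^2$.
\item[{\bf R2.}] $R(z)$ preserves $(V_0\otimes V_0)\oplus(V_1\otimes V_1)$. On $(V_0\otimes V_1)\oplus(V_1\otimes V_0)$ it equals $\sigma+h(z)$, where $\sigma$ is a constant involution exchanging the two summands.
\item[{\bf R3.}] There are a nonzero symmetric or antisymmetric tensor $c=c_0+c_1$, with $c_a\in V_a\otimes V_a$, and a nonzero scalar function $\gamma(z)$ such that
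$$R_2(v/z)(c\otimes w)=\gamma(z)\,R_1(z)(w\otimes c)\qquad(w\in V).$$
\end{itemize}
\end{definition}

The usual intertwining elements $\Phi_i=T_i-\xi(1-X_i/X_{i+1})^{-1}$ satisfy the braid relations, together with $\Phi_i^2=1-h(y_i/y_{i+1})^2$ and $\Phi_if=s_i(f)\Phi_i$ for $f\in\cA_k$. Here $s_i$ exchanges the $i$-th and $(i+1)$-st variables. By Lemma \ref{cokernel}, $M_2/\bV^2$ and $M_3/\bV^3$ are torsion modules. Since $\Phi_1$ has degree $0$, there is a rational function $R(z)$ such that, on the localizations of $M_2$ and $M_3$,
\begin{equation}\label{Phi}
\Phi_i(fw)=s_i(f)\,R_i(y_i/y_{i+1})\,w\qquad(f\in\C(y_1,\dots,y_k),\ w\in V^{\otimes k}).
\end{equation}

\begin{proposition}\label{padicR}
The function $R(z)$ is an orthogonal $R$-matrix.
\end{proposition}

\begin{proof}
Condition R1 restates the relations between the $\Phi_i$. The first part of R2 holds because the $X_i$ have even degree. By Lemma \ref{exchange}, $T_1$ restricts to an isomorphism $\sigma:U_1U_0\to U_0U_1$. The quadratic relation then gives $T_1=\sigma^{-1}+\xi$ on $U_0U_1$. Substituting in the definition of $\Phi_1$ gives the second part of R2.

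For R3, apply Lemma \ref{cokernel} (3) to $\bd$. Elements of $M_2\bV+\bV M_2$ have no pole along $y_1=vy_3$. With $z=y_1/y_2$ and $z'=y_2/y_3$, it follows that
$$\frac{R_2(z')(\tilde c(zz')\otimes w)-\gamma\,R_1(z)(w\otimes\tilde c(zz'))}{(zz')^2-Q}$$
has no pole along $zz'=v$. This is the identity in R3, and Lemma \ref{residue} gives the properties of $c$.
\end{proof}

\section{Uniqueness of orthogonal $R$-matrices}\label{sec:unique}

\begin{proposition}\label{unique}
Let $(V,R)$ be an orthogonal $R$-matrix. The restriction of $R(z)$ to each $V_a\otimes V_a$ has a pole at $z=v$. If $(V',R')$ is another orthogonal $R$-matrix, then for every $k$ there is an isomorphism $V^{\otimes k}\to V'^{\otimes k}$ that respects the summands $V_{a_1}\otimes\dots\otimes V_{a_k}$ and carries each $R_i(z)$ to $R'_i(z)$.
\end{proposition}

\begin{proof}
Throughout, $\{a,b\}=\{0,1\}$. On $V_a\otimes V_a$ write $R=A^a+B^a$, where $A^a$ takes values in $V_a\otimes V_a$ and $B^a$ in $V_b\otimes V_b$.

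\medskip\noindent{\it Step 1: the form of $A^a$ and $B^a$.}
For $w\in V_a$, the four components of R3 are
\begin{align}
\sigma_2(c_b\otimes w)&=\gamma\,\sigma_1(w\otimes c_b),\label{cr1}\\
B^a_2(v/z)(c_a\otimes w)&=\gamma\,h(z)\,w\otimes c_b,\label{cr2}\\
h(v/z)\,c_b\otimes w&=\gamma\,B^a_1(z)(w\otimes c_a),\label{cr3}\\
A^a_2(v/z)(c_a\otimes w)&=\gamma\,A^a_1(z)(w\otimes c_a).\label{cr4}
\end{align}
Choose $b$ with $c_b\ne0$. Then \eqref{cr1} shows that $\gamma$ is constant, and \eqref{cr2} shows that $c_a$ is a nondegenerate tensor. Exchanging $a$ and $b$, we see that both are nondegenerate. Define the linear form $\kappa_a$ on $V_a\otimes V_a$ by the equivalent conditions
$$(1\otimes\kappa_a)(c_a\otimes w)=\gamma w,\qquad(\kappa_a\otimes1)(w\otimes c_a)=\gamma w.$$
Equations \eqref{cr2} and \eqref{cr3} give
\begin{equation}\label{Bform}
B^a(z)=h(v/z)\,c_b\,\kappa_a,\qquad\gamma^2=1.
\end{equation}
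This proves the assertion about poles. Put $e^a=c_a\kappa_a$.

Now take the component of the braid relation that maps $V_b\otimes V_a\otimes V_a$ to $V_a\otimes V_b\otimes V_a$. It is
$$h(z)h(zz')\,\sigma_1+h(z')\,\sigma_1A^a_2(zz')=h(z')\,\sigma_1A^a_2(z)+\sigma_2B^b_1(zz')B^a_2(z).$$
By \eqref{Bform} and \eqref{cr1}, this reduces to
$$h(z')\bigl(A^a(zz')-A^a(z)\bigr)=h(v/z)\,h(v/zz')\,e^a-h(z)h(zz').$$
Divide by $h(z')$ and let $z'\to\infty$. We find that $g^a=A^a(\infty)$ exists and that
\begin{equation}\label{Aform}
A^a(z)=g^a+\frac{\xi}{z^2-1}+\frac{\xi Q}{Q-z^2}\,e^a.
\end{equation}

\medskip\noindent{\it Step 2: the eigenvalues of $g^a$.}
Letting $z\to\infty$ in the second equation of R1 gives
\begin{equation}\label{skein}
(g^a)^{-1}=A^a(0)=g^a-\xi+\xi e^a.
\end{equation}
So $g^a$ commutes with $e^a$. Hence $g^ac_a=\beta_ac_a$ and $\kappa_ag^a=\beta_a\kappa_a$, where
$$\beta_a-\beta_a^{-1}=\xi\,(1-\kappa_a(c_a)).$$
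The symmetry of $c$ implies that $\kappa_0(c_0)=\kappa_1(c_1)=\pm2$. Therefore $\beta_0=\beta_1$ or $\beta_0\beta_1=-1$.

The other component of the same equation of R1 is $A^b(z)B^a(1/z)+B^a(z)A^a(1/z)=0$. Multiplying by $z$ and letting $z\to\infty$ gives $\beta_0\beta_1=Q$. Thus $\beta_0=\beta_1=\pm v$. The value $v$ would force $\kappa_a(c_a)=0$, so
$$\beta_a=-v,\qquad\kappa_a(c_a)=2.$$

\medskip\noindent{\it Step 3: a normal form for $g^a$.}
Fix $a$ and drop it from the notation. By \eqref{skein} and Step 2, there are complementary projectors $e/2$, $p_+$, $p_-$ on whose images $g$ acts by $-v$, $v$, $-v^{-1}$. For $Z\in\End(V_a\otimes V_a)$, define $Z^\circ$ by
$$Z_2(c\otimes w)=\gamma\,Z^\circ_1(w\otimes c)\qquad(w\in V_a).$$
Then $1^\circ=e$ and $e^\circ=1$, and \eqref{cr4} at $z=\infty$ gives $(g^{-1})^\circ=g$. Since
$$g=-v^{-1}+(v+v^{-1})p_+-\tfrac{\xi}2e,\qquad g^{-1}=-v+(v+v^{-1})p_++\tfrac\xi2e,$$
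we obtain
$$p_+^\circ=\tfrac12-p_-,\qquad p_-^\circ=\tfrac12e-p_+.$$
In particular $p_+$ and $p_-$ are nonzero. Their ranks have sum $3$.

For $\omega\in\End(V_a)$, define $\bar\omega$ by $(1\otimes\omega)c=(\bar\omega\otimes1)c$. Every operator of rank one has the form $Z=(\omega\otimes1)e(\omega'\otimes1)$, and then $Z^\circ=\bar\omega'\otimes\omega$. This cannot have rank $3$. If $p_-$ had rank one, then $p_-^\circ$ would have rank $3$. So $p_+$ has rank one, and we can write
$$2p_+=(\omega\otimes1)e(\omega'\otimes1),\qquad 1-2p_-=\bar\omega'\otimes\omega.$$
Since $1-2p_-$ is an involution, we may rescale so that $\omega^2=\omega'^2=1$. It fixes $c$, so $\omega'=\omega$. It fixes $(\omega\otimes1)c$, so $\bar\omega$ commutes with $\omega$. Finally, $\omega$ is not scalar, because $2p_+\ne e$. Hence $\bar\omega=\pm\omega$.

Choose an eigenbasis $f^1_+,f^1_-$ for $\omega$, and define bases $f^i_\pm$ of $V_a$ recursively by
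$$c=f^i_+\otimes f^{i+1}_++f^i_-\otimes f^{i+1}_-.$$
All of these are eigenbases for $\omega$. The image of $p_+$ is spanned by $f^i_+\otimes f^{i+1}_+-f^i_-\otimes f^{i+1}_-$, and the image of $p_-$ by the two vectors $f^i_\pm\otimes f^{i+1}_\mp$. So the matrices of $g$ and $e$ in the basis $f^i_s\otimes f^{i+1}_{s'}$ are {\it universal}, meaning that they depend only on $v$. Also $\kappa(f^i_s\otimes f^{i+1}_{s'})=\delta_{ss'}$, which gives $f^{i+2}_s=\gamma f^i_s$.

\medskip\noindent{\it Step 4: a basis of $V^{\otimes k}$.}
Write $f^i_{a,s}$ for the bases just constructed. To each word $\mathbf w=(a_1,s_1)\cdots(a_k,s_k)$ we attach a vector $[\mathbf w]\in V_{a_1}\otimes\dots\otimes V_{a_k}$. If the word is {\it sorted}, that is, $a_1\le\dots\le a_k$, put $[\mathbf w]=\bigotimes_if^i_{a_i,s_i}$. Extend the definition by requiring $\sigma_i$ to exchange the $i$-th and $(i+1)$-st letters whenever $a_i\ne a_{i+1}$. This is consistent, since two shortest ways of sorting a binary word differ only by commuting disjoint exchanges.

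Suppose that $a_i=a_{i+1}=a$. The word can be sorted while keeping these two letters adjacent. At $z=z'=\infty$, the braid relation gives $\sigma_2\sigma_1g^a_2=g^a_1\sigma_2\sigma_1$ on $V_b\otimes V_a\otimes V_a$. Hence $g^a_i$ acts on the two letters by the universal matrix of Step 3. By \eqref{skein}, so does $e^a_i$.

Let $C_{i,a}:V^{\otimes(k-2)}\to V^{\otimes k}$ be $\gamma^{k-i-1}$ times the insertion of $c_a$ in positions $i,i+1$. We claim that $C_{i,a}[\mathbf w]=[\mathbf w^+]+[\mathbf w^-]$, where $\mathbf w^s$ is $\mathbf w$ with $(a,s)(a,s)$ inserted. If $\mathbf w^s$ is sorted, this follows from $f^{j+2}=\gamma f^j$. The general case follows by sorting, because \eqref{cr1} says that moving the inserted pair past a letter in $V_b$ changes $C_{i,a}$ into $C_{i\pm1,a}$.

Now $e^a_i=C_{i,a}K$ for a unique map $K$. Its matrix is universal because those of $e^a_i$ and $C_{i,a}$ are. Hence $(c_b\kappa_a)_i=C_{i,b}K$ also has a universal matrix. By R2, \eqref{Bform} and \eqref{Aform}, every $R_i(z)$ has a universal matrix in the basis $[\mathbf w]$. Matching the bases for $V$ and $V'$ completes the proof.
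\end{proof}

\section{A multiplicity formula for even lines}\label{sec:formula}

\subsection{Reduction to relations in rank two}

Let $\rho$ be even. Let $\cH^{(i)}\subset\cH_k$ be generated by $\cA_k$ and $T_i$, and put $N_i=\bV^{i-1}M_2\bV^{k-i-1}$. By Lemma \ref{residue}, $N_i$ embeds in $\C(y_1,\dots,y_k)\otimes V^{\otimes k}$, where the action of $T_i$ is given by \eqref{Phi}. By Propositions \ref{padicR} and \ref{unique}, $T_1(U_aU_a)$ is not contained in $\bV^2$. Any nonzero homogeneous element generates $D$, so
\begin{equation}\label{gen}
T_1(U_aU_a)\text{ generates }D\text{ over }\cA_2\qquad(a=0,1).
\end{equation}
In particular $N_i=\bV^k+T_i\bV^k$.

\begin{proposition}\label{evenpres}
The module $M_k$ is the quotient of $\cH_k\otimes_{\cA_k}\bV^k$ by the submodule generated by the kernels of the maps $\cH^{(i)}\otimes_{\cA_k}\bV^k\to N_i$.
\end{proposition}

\begin{proof}
Call this quotient $M'_k$. It maps to $M_k$, isomorphically for $k\le2$. Let $k\ge3$. We use $\bV^k$ and $N_i$ also for their images in $M'_k$, and first show that
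\begin{equation}\label{straighten}
T_jN_{j+1}\subset\cH^{(j+1)}N_j=N_j+T_{j+1}N_j.
\end{equation}
We may assume that $k=3$ and $j=1$. Put $Z=\cH^{(2)}N_1$, which contains $N_2$. The set of $x\in N_2$ with $T_1x\in Z$ is an $\cA_3$-submodule containing $\bV^3$. Let $w\in U_aU_bU_a$, where $\{a,b\}=\{0,1\}$. By Lemma \ref{exchange}, $T_1w$ and $T_2w$ lie in $\bV^3$. Thus $T_1(T_2T_1w)=T_2T_1T_2w\in Z$, and the submodule contains $T_2T_1w$. The vectors $T_1w$ span $U_bU_aU_a$ modulo $U_aU_bU_a$, so the submodule contains $T_2(U_bU_aU_a)$. By \eqref{gen}, these spaces generate $N_2/\bV^3$. This proves \eqref{straighten}.

It follows that $T_1\cdots T_jN_{j+1}\subset\cH_{1,k-1}T_1\cdots T_{j-1}N_j$. With \eqref{cosets}, this gives $M'_k=\cH_{1,k-1}N_1$.

Let $Z'$ be the image of $\bV\otimes M'_{k-1}$ in $M'_k$. By induction, $Z'$ maps isomorphically onto $\bV M_{k-1}$. We have just shown that $M'_k/Z'$ is a quotient of $\cH_{1,k-1}\otimes_{\cH_{1,1,k-2}}(D\otimes M'_{k-2})$. By induction and Lemma \ref{cokernel} (2), this induced module maps isomorphically to $M_k/\bV M_{k-1}$. Hence $M'_k\cong M_k$.
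\end{proof}

\subsection{Proof of Theorem \ref{main} (1)}

The operators $\tau_i$ make $W^{\otimes k}$ a module over the finite Hecke algebra $\cH^f_k$ generated by the $T_i$ \cite{Ji}. Put
$$\bW_k=\cH_k\otimes_{\cH^f_k}W^{\otimes k}=\cA_k\otimes W^{\otimes k}.$$
In the $i$-th factor, use the basis $\bar e_0=e_0$, $\bar e_1=y_i^{-1}e_1$. Then $\Phi_i$ acts on the localization of $\bW_k$ as in \eqref{Phi}, through the matrix
$$R^W(z)(\bar e_a\otimes\bar e_a)=\mu(z)\,\bar e_a\otimes\bar e_a,\qquad R^W(z)(\bar e_a\otimes\bar e_b)=\bar e_b\otimes\bar e_a+h(z)\,\bar e_a\otimes\bar e_b,$$
where $a\ne b$ and $\mu(z)=(v-v^{-1}z^2)/(z^2-1)$. We have
$$\mu(z)\mu(1/z)=1-h(z)^2,\qquad\mu(v/z)=\mu(z)^{-1},\qquad h(v/z)=h(z)/\mu(z).$$
For $c^W=\bar e_0\otimes\bar e_1+\bar e_1\otimes\bar e_0$, the last two identities give
\begin{equation}\label{Wcross}
R^W_2(v/z)(c^W\otimes w)=\mu(z)^{-1}R^W_1(z)(w\otimes c^W).
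\end{equation}

Write $\boxtimes$ for the tensor product of two copies of $\bW_k$ over $\cA_k$. On the localization of $\bW_k\boxtimes\bW_k$, define
\begin{equation}\label{square}
\Phi_i(w\boxtimes w')=\mu(y_i/y_{i+1})^{-1}\,\Phi_iw\boxtimes\Phi_iw'.
\end{equation}
The corresponding matrix is $R'=\mu^{-1}R^W\boxtimes R^W$. Let $V'_a$ be spanned by the vectors $\bar e_i\boxtimes\bar e_j$ with $i+j\equiv a\pmod2$. Then $R'$ is an orthogonal $R$-matrix. Indeed, R1 is inherited from $R^W$. For R2, note that on a basis vector of $V'_a\otimes V'_b$ with $a\ne b$, exactly one copy of $R^W$ acts by the scalar $\mu$. Condition R3 follows from \eqref{Wcross}, with $c=c^W\boxtimes c^W$ and $\gamma=1$.

The lattice $\bW_1\boxtimes\bW_1$ is generated by $V'_0$ and $y_1V'_1$. Proposition \ref{unique} therefore gives an $\cA_k$-linear isomorphism
\begin{equation}\label{ident}
\bV^k\cong\bW_k\boxtimes\bW_k=\cA_k\otimes W^{\otimes k}\otimes W^{\otimes k}
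\end{equation}
that respects each $T_i$ after localization.

Let $w,w'\in W^{\otimes k}$ be eigenvectors of $\tau_i$, and let $d$ of them have eigenvalue $v$. Put $u=X_i/X_{i+1}$. We have $T_i+v^{-1}=\Phi_i-\mu$. Also $\Phi_iw$ is $\mu w$ or $\mu\frac{Qu-1}{Q-u}w$, according as the eigenvalue of $w$ is $-v^{-1}$ or $v$. So $T_i+v^{-1}$ multiplies $w\boxtimes w'$ by
$$\mu\left(\Bigl(\frac{Qu-1}{Q-u}\Bigr)^d-1\right)=
\begin{cases}0&\text{if }d=0,\\ v+v^{-1}&\text{if }d=1,\\ v^{-1}(Q^2-1)(1+u)/(Q-u)&\text{if }d=2.\end{cases}$$
The last fraction is in lowest terms, and $\cH^{(i)}=\cA_k\oplus\cA_kT_i$. Hence the annihilator of $w\boxtimes w'$ in $\cH^{(i)}$ is generated by the element displayed in Theorem \ref{main} (1). As $w$ and $w'$ run through an eigenbasis, $N_i$ is the direct sum of the modules $\cH^{(i)}(w\boxtimes w')$. By Proposition \ref{evenpres}, $M_k$ is thus generated by $W^{\otimes k}\otimes W^{\otimes k}$ with exactly the relations of the theorem.\hfill$\square$

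\section{Evaluating the formula}\label{sec:eval}

\subsection{Generic representations}\label{sec:generic}

Let $\delta$ have length $a$. Then $\bM(\delta)$ is one-dimensional, with $T_i=-v^{-1}$ and $X_i=QX_{i+1}$. On an odd line, Theorem \ref{main} (2) gives the stated value of $m(\delta)$.

On an even line, the equations say that $\phi(w,w')=0$ whenever $w$ or $w'$ is a $v$-eigenvector of some $\tau_i$. The $v$-eigenspace of $\tau$ is spanned by $e_1\otimes e_0+v\,e_0\otimes e_1$. So $\phi$ is an arbitrary bilinear form on the part of degree $a$ of the algebra $\C\langle e_0,e_1\rangle/(e_1e_0+ve_0e_1)$. This part has dimension $a+1$, and hence $m(\delta)=(a+1)^2$.

The factors of an irreducible product $\delta_1\times\dots\times\delta_t$ may be reordered so that, on each line, their left endpoints do not decrease. Lemma \ref{product} then proves Theorem \ref{closed} (1).

\medskip\noindent{\it Remark.} Take $n$ even and $\rho$ a character with $\rho(-1)=-1$. We find that the Steinberg representation has a nonzero linear form transforming by $\det$ under an orthogonal group. For $n\ge4$, this differs from the assertion about special orthogonal groups at the end of \cite[Theorem 1.2]{WZ}. It can be checked directly. On the orthogonal group of the anti-diagonal form, the Iwahori-invariant matrix coefficient of the Steinberg representation has sign $\det$. Its integral against $\det$ converges by \cite{GO}, and is therefore positive.

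\subsection{Maps between induced representations}

From now on, $\rho$ is even and we regard $M_k$ as the module presented in Theorem \ref{main} (1). For a fixed $k$, the isomorphism \eqref{ident} identifies each product map $M_{k_1}\otimes\dots\otimes M_{k_t}\to M_k$ with the evident map of presented modules. Indeed, by Proposition \ref{evenpres}, the source is presented by $\bV^k$ and those relations whose positions $i,i+1$ lie in a single block.

For $\pi$ of finite length on the line of $\rho$, put
$$Y(\pi)=\Hom_{\cH_k}(\bW_k,\bM(\pi))=\Hom_{\cH^f_k}(W^{\otimes k},\bM(\pi)).$$
This functor is exact, and $Y(\pi_1\times\pi_2)=Y(\pi_1)\otimes Y(\pi_2)$ by Frobenius reciprocity. We saw in \S\ref{sec:generic} that $\Hom(\cC,\delta)=Y(\delta)\otimes Y(\delta)$. So for any product $\nabla=\delta_1\times\dots\times\delta_t$, restriction to open pieces gives a map
$$\res:\Hom(\cC,\nabla)\to Y(\nabla)\otimes Y(\nabla).$$
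By Lemma \ref{product}, it is bijective when the left endpoints do not decrease.

A {\it sign vector} is one on which every $T_i$ acts by $-v^{-1}$. The sign vectors of the coinduced module $\bM(\nabla)$ form a line, which we identify with $\C$ by evaluation at $1$. We need two kinds of surjection $f_0$ with irreducible target \cite{Ze}:
\begin{itemize}
\item the isomorphism $\delta\times\delta'\to\delta'\times\delta$, when one segment contains the other;
\item the quotient map $\delta[\alpha,\beta]\times\delta[\alpha',\beta']\to\delta[\alpha,\beta']\times\delta[\alpha',\beta]$, when $\alpha<\alpha'\le\beta+1\le\beta'$. An empty segment is omitted.
\end{itemize}
Normalize $f_0$ to be the identity on sign lines. An {\it elementary map} is a map $1\times f_0\times1$ between products.

\begin{lemma}\label{natural}
If $f$ is an elementary map, then $\res(f\circ\phi)=(Y(f)\otimes Y(f))\res(\phi)$.
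\end{lemma}

\begin{proof}
Restriction may be carried out in stages, so we may assume that $f=f_0$. Let $\bW^-$ be the space of sign vectors in $\bW_k$. Each $\psi\in Y(\nabla)$ restricts to a linear form $\psi^-$ on $\bW^-$. If $w,w'\in\bW^-$, then $w\boxtimes w'$ is a sign vector of $M_k$, by \eqref{square} applied in each $N_i$. So $\phi$ gives a bilinear form $\phi^-$ on $\bW^-$. If $\res(\phi)=\sum\psi_l\otimes\psi'_l$, then $\phi^-=\sum\psi_l^-\otimes\psi_l'^-$.

Composition with $f$ changes none of these forms. Thus the two sides of the asserted identity give the same bilinear form on $\bW^-$. For the irreducible target of $f$, the map $\psi\mapsto\psi^-$ is injective, since a nonzero $\psi$ is surjective. The two sides are therefore equal.
\end{proof}

\subsection{Ladder representations}

Use the notation of Theorem \ref{closed} (2). Let $\nabla$ be the product of the $\delta[\alpha_j,\beta_j]$, and put $Y=Y(\nabla)$. If $n_j>0$, let $f_j$ be the elementary quotient map in positions $j,j+1$. Otherwise let $f_j=0$. Put $Y_j=\ker Y(f_j)$.

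Lapid and M\'inguez \cite[Theorem 1]{LM} prove, in dual form, that $\pi=\bigcap_j\ker f_j$. They also prove that $\pi=\det(\delta[\alpha_i,\beta_j])$ in the Grothendieck ring, where an entry is $1$ if its length is zero and $0$ if its length is negative. The source and target of $f_j$ have increasing left endpoints. By Lemma \ref{natural}, $\res$ therefore gives an isomorphism
\begin{equation}\label{ladder}
\Hom(\cC,\pi)\cong\bigcap_j\,(Y_j\otimes Y+Y\otimes Y_j).
\end{equation}

\begin{lemma}\label{basis}
The space $Y$ has a basis indexed by $\Gamma$ such that each $Y_j$ is spanned by the vectors indexed by $\Gamma_j$.
\end{lemma}

\begin{proof}
By Schur--Weyl duality \cite{Ji}, the functor $Y$ takes values in modules over the quantum group of $\mathfrak{gl}_2$ with parameter $-v^{-1}$, compatibly with tensor products. If $\delta$ has length $a$, then $Y(\delta)$ is the symmetric power $S^a$, with weight basis $x_0,\dots,x_a$. By the determinantal formula and the Jacobi--Trudi identity, the character of $Y(\pi)$ is a skew Schur function in two variables. Its diagram has rows of lengths $a_j$, and rows $j$ and $j+1$ overlap in $\max(n_j,0)$ columns. The filling with $c_j$ ones followed by twos in row $j$ is semistandard exactly when $\bc\in\bigcap_j\Gamma_j$.

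For any set $I$ of indices, $\bigcap_{j\in I}\ker f_j$ is a product of shorter ladders. Applying the preceding paragraph to them gives
\begin{equation}\label{dims}
\dim\bigcap_{j\in I}Y_j=\#\bigcap_{j\in I}\Gamma_j.
\end{equation}

Order the basis $x_{c_1}\otimes\dots\otimes x_{c_t}$ of $Y$ lexicographically. We claim that the leading indices of the nonzero elements of $Y_j$ form the set $\Gamma_j$. We may assume that there are two rows, of lengths $a,a'$, with overlap $n>0$. Take the one-dimensional submodule of $S^n\otimes S^n$, insert it between the factors of $S^{a-n}\otimes S^{a'-n}$, and multiply into $S^a\otimes S^{a'}$. The image of $x_i\otimes x_{i'}$ has leading index $(i+n,i')$. So the image is a submodule with leading indices $\Gamma_j$, and it has the same character as $Y_j$. Since $S^a\otimes S^{a'}$ is multiplicity-free, the image is $Y_j$. This proves the claim.

By \eqref{dims}, the leading indices of $\bigcap_{j\in I}Y_j$ form exactly the set $\bigcap_{j\in I}\Gamma_j$. For each $\bc$, choose a vector with leading index $\bc$ that lies in all the $Y_j$ with $\bc\in\Gamma_j$. These vectors form the required basis.
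\end{proof}

Theorem \ref{closed} (2) follows from \eqref{ladder} and Lemma \ref{basis}.

For a Speh representation, $n_j=a$, so $\Gamma_j$ is defined by $c_j=a$ and $c_{j+1}=0$. If $t=2$, then $\Gamma_1$ is a single point and the count is $2(a+1)^2-1$. If $t\ge3$, then $\Gamma_j\cap\Gamma_{j+1}$ is empty. So one of $\bc,\bc'$ must lie in $\Gamma_j$ for all odd $j$, and the other for all even $j$. Each of the two choices leaves two of the $2t$ coordinates free. This proves Theorem \ref{closed} (3).\hfill$\square$

\subsection{Proof of Theorem \ref{counter}}

First consider a ladder with at least three segments, all of which have a point in common. Then $n_j+n_{j+1}>a_{j+1}$, so $\Gamma_j\cap\Gamma_{j+1}$ is empty and $Y_j\cap Y_{j+1}=0$. By Lemma \ref{basis}, the space in \eqref{ladder} is
\begin{equation}\label{parity}
(Y_{\rm odd}\otimes Y_{\rm even})\oplus(Y_{\rm even}\otimes Y_{\rm odd}),
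\end{equation}
where $Y_{\rm odd}$ and $Y_{\rm even}$ are the intersections of the $Y_j$ over odd and even $j$. For any one $j$, the sum $Y_j\otimes Y_{j+1}+Y_{j+1}\otimes Y_j$ is direct. Thus any three consecutive segments already determine the two components of an element of \eqref{parity}. The same statements hold when the ladder is a block of consecutive factors in a longer product.

Now put $\delta_j=\delta[j,b_j]$, and form the products of these representations in the two orders
$$1,2,3,\ \ 4,5,6,\ \ 7,8,9,10,\ \ 11,12,13\qquad\text{and}\qquad 1,2,3,\ \ 7,8,9,10,\ \ 4,5,6,\ \ 11,12,13.$$
Each of the segments $4,5,6$ contains each of the segments $7,\dots,10$. Hence a sequence of elementary isomorphisms identifies the two products. Call the common representation $\nabla$. By Lemma \ref{natural}, the identification is compatible with $\res$.

The first order splits into the ladders $(1,\dots,6)$ and $(7,\dots,13)$. The second splits into the ladders $(1,2,3,7,8,9,10)$ and $(4,5,6,11,12,13)$. All the segments contain $13$. For neighbors $i,j$ in one of these ladders, let $K_{i,j}\subset\nabla$ be the kernel of the elementary quotient map, and put $Y_{i,j}=Y(K_{i,j})$. If $i,j$ are neighbors in both orders, the two definitions agree. Indeed, the identification is a multiple of the leading term of the standard intertwining operator that exchanges $\delta_4\times\delta_5\times\delta_6$ and $\delta_7\times\dots\times\delta_{10}$, and this operator is functorial in its two arguments.

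The representation $\pi$ is the unique irreducible subrepresentation of $\nabla$, so it lies in every $K_{i,j}$. Let $\phi\in\Hom(\cC,\pi)$. By Lemma \ref{natural}, $\res(\phi)$ lies in the space \eqref{parity} for each of the four ladders. Write $\res(\phi)=\phi^++\phi^-$, with $\phi^+\in Y_{1,2}\otimes Y_{2,3}$ and $\phi^-\in Y_{2,3}\otimes Y_{1,2}$.

The ladders $(1,\dots,6)$ and $(4,5,6,11,12,13)$ share three consecutive segments, so they give the same two components. Following the parities along them, we get
$$\phi^+\in Y_{11,12}\otimes Y_{12,13}.$$
The same reasoning applies to $(1,2,3,7,8,9,10)$ and $(7,\dots,13)$. This route is one step longer, so it gives
$$\phi^+\in Y_{12,13}\otimes Y_{11,12}.$$
Since $Y_{11,12}\cap Y_{12,13}=0$, we have $\phi^+=0$. In the same way $\phi^-=0$. As $\res$ is injective, $\phi=0$.

The lengths of the segments have sum $169$. Taking $\rho$ to be the trivial character of $F^\times$ gives the last assertion of the theorem.\hfill$\square$

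\end{document}
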